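\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Cp}{\mathbb{C}^+}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sect}[1]{\bigskip\begin{center}{\bf\large #1}\end{center}}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1}}

\title{Majorants for arbitrary model spaces \\ and quasianalyticity for canonical systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy
\noindent
{\bf Abstract.}
Let $\Theta$ be an arbitrary inner function in the upper half-plane. We determine how fast a nonzero element of $K_\Theta=H^2\ominus\Theta H^2$ can decay along the real line. For every sufficiently regular majorant $w$ we find, up to a constant factor independent of $\Theta$, the supremum of those $a$ for which $f/w^a\in L^2$ for some nonzero $f\in K_\Theta$. The answer is an explicit condition on the Hamiltonian of the canonical system generated by $\Theta$. The same condition governs weighted polynomial approximation with respect to any Poisson-finite measure. We deduce an exact formula for the limit exponent of decay, a Denjoy--Carleman theorem for all canonical systems, and a description of the model spaces in which the Beurling--Malliavin theorem holds.

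\sect{Introduction}

Let $\Theta$ be a nonconstant inner function in the upper half-plane $\Cp$, and let $K_\Theta=H^2\ominus\Theta H^2$ be its model space. We call $w=e^{-\Omega}$ an {\it admissible majorant} for $K_\Theta$ if some nonzero $f\in K_\Theta$ satisfies $|f|\le w$ a.e.\ on $\R$. We call $w$ {\it admissible in the mean} if $f/w\in L^2(\R)$ for some nonzero $f\in K_\Theta$. We always assume that $0<w\le1$. Either property implies that
\begin{equation}\label{log}
\int_\R\frac{\Omega(x)}{1+x^2}\,dx<\infty .
\end{equation}
For $\Theta=e^{iaz}$, that is, for the Paley--Wiener spaces, condition (\ref{log}) is also sufficient when $\Omega$ is even and increases on $[0,\infty)$. This is the Fourier form of the Denjoy--Carleman theorem. By the Beurling--Malliavin theorem \cite{bm}, it is sufficient for Lipschitz $\Omega$ as well.
\smallskip

Havin and Mashreghi \cite{hm} began the study of other inner functions. Baranov, Borichev and Havin \cite{bbh} showed that the answer depends on $\Theta$ in an intricate way, even for the simplest majorants. For the Blaschke product with zeros $n+i$, $n\in\mathbb N$, the integral (\ref{log}) has to be replaced by $\int_1^\infty\Omega(x)x^{-3/2}dx$. For the zeros $n^\beta+i$, the supremum of those $\alpha$ for which $\exp(-|x|^\alpha)$ is admissible equals $1/\beta$, $1/2$ or $1/\beta-1$, according to the range of $\beta$. For the zeros $n+iy_n$, $n\in\mathbb Z$, with very small $y_n$, no rapid decay is possible.
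\smallskip

Later work has dealt mainly with inner functions whose argument is regular. Makarov and Poltoratski \cite{mp} developed the Beurling--Malliavin theory for arguments with a power-like derivative. Bergman \cite{be} gave a sufficient condition of admissibility in the locally doubling case; see also the survey \cite{bh}. For general $\Theta$ there is the parametrization of admissible majorants in \cite{hm}, and Baranov and Woracek \cite{bw} described the de Branges subspaces generated by majorants. These general results do not tell us which rates of decay occur in a given space.
\smallskip

We answer this question for all inner functions. We use the Hamiltonian $H$ of the canonical system associated with $\Theta$ in place of the zeros. Roughly speaking, an interval $I$ lets a function gain one more power of $x$, at the price $(\det\int_IH)^{-1/2}$. Each interval can be used only once, and the intervals have to be used from right to left.
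\smallskip

We write $[s]$ for the integer part of $s$ and $|I|$ for the length of an interval $I$. Intervals are {\it non-overlapping} if their interiors are disjoint. The letters $c,C$ stand for positive constants, not necessarily the same in different formulas, and $g\asymp h$ means $ch\le g\le Ch$. The supremum of the empty set is $0$.

\sect{\S 1. Main results}

A {\it Hamiltonian} is a measurable function $H$ on $[0,\infty)$ whose values are real symmetric nonnegative $2\times2$ matrices of trace $1$. We exclude the trivial case where $H$ is a constant matrix of rank one. Let $L^2(H)$ be the space of vector functions with the norm $\|y\|^2=\int_0^\infty\langle Hy,y\rangle\,dt$. For nonreal $z$ the canonical system
\begin{equation}\label{cs}
y'(t)=zJH(t)y(t),\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},
\end{equation}
has a unique solution $\psi_z\in L^2(H)$ with initial value of the form $\psi_z(0)=(m(z),1)^T$. By de Branges' theorem \cite{br,re}, the map $H\mapsto m$ is a bijection onto the set of analytic maps of $\Cp$ into itself. We write
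\begin{equation}\label{herg}
m(z)=b_0+bz+\int_\R\Big(\frac1{x-z}-\frac{x}{1+x^2}\Big)d\mu(x),
\end{equation}
where $b_0\in\R$, $b\ge0$, and $\mu\ge0$ is Poisson-finite, that is, $\int(1+x^2)^{-1}d\mu<\infty$. We call $H$ the {\it Hamiltonian of $\Theta$} if $\Theta=(m-i)/(m+i)$, and the {\it Hamiltonian of $\mu$} if $b_0=b=0$. Thus every nonconstant inner function and every nonzero Poisson-finite measure has a Hamiltonian.
\smallskip

For a compact interval $I\subset[0,\infty)$ put
$$
\delta(I)=\Big(\det\int_IH(t)\,dt\Big)^{1/2}.
$$
A {\it chain} is an infinite sequence of intervals $I_1,I_2,\dots$ such that
$$
\delta_k:=\delta(I_k)>0\quad\mbox{and}\quad\max I_{k+1}\le\min I_k\quad\mbox{for all }k.
$$

Let $p>1$. We say that $w=e^{-\Omega}$ is {\it $p$-regular} if $\Omega$ is even, nondecreasing and unbounded on $[0,\infty)$, and $\Omega(e^s)^{1/p}$ is convex for $s\ge0$. The regularity condition of \cite{bbh} is the limit case $p=1$. The majorants $\exp(-|x|^\alpha)$ and $\exp(-(\log^+|x|)^p)$ are $p$-regular, and so is any positive power of a $p$-regular majorant. Put
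$$
M_n(w)=\sup_{x\ge1}x^nw(x),\qquad n\ge0,
$$
and define three numbers in $[0,\infty]$:
\begin{align*}
A(w,\Theta)&=\sup\{a>0:\ w^a\mbox{ is admissible in the mean for }K_\Theta\},\\
A(w,\mu)&=\sup\{a>0:\ \mbox{polynomials are not dense in }L^2(w^{2a}\mu)\},\\
D(w,H)&=\sup\{a>0:\ \inf_n\delta_1\cdots\delta_n\,M_n(w^a)>0\mbox{ for some chain}\}.
\end{align*}

\head{Theorem 1.1.} {\it For each $p>1$ there is a constant $C_p$ such that the following statements hold for all $p$-regular majorants $w$.

1. If $\Theta$ is any nonconstant inner function and $H$ is its Hamiltonian, then
$$
C_p^{-1}D(w,H)\le A(w,\Theta)\le C_p\,D(w,H).
$$

2. The same inequalities hold for $A(w,\mu)$, if $\mu$ is any nonzero Poisson-finite measure and $H$ is its Hamiltonian.

3. If $\Theta$ is meromorphic in $\mathbb C$ and $\log^+|\Theta'(x)|=o(\Omega(x))$ as $|x|\to\infty$, then $A(w,\Theta)$ is also the supremum of those $a$ for which $w^a$ is admissible for $K_\Theta$.}
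\medskip

Statement 3 applies to every Blaschke product with $\inf\im z_n>0$, since then $|\Theta'(x)|\le C(1+x^2)$. No assumption on the distribution of the zeros is needed.
\smallskip

For the limit exponent studied in \cite{bbh} we get an exact formula. Let $\alpha(\Theta)$ be the supremum of those $\alpha>0$ for which $\exp(-|x|^\alpha)$ is admissible in the mean. If $\Theta$ is meromorphic and $|\Theta'|$ has polynomial growth on $\R$, the words ``in the mean'' may be dropped.

\head{Theorem 1.2.} {\it For every nonconstant inner function $\Theta$,
$$
\alpha(\Theta)=\sup\ \liminf_{n\to\infty}\frac{\log n}{\log(1/\delta_n)},
$$
where the supremum is taken over all chains.}
\medskip

These results rest on a quasianalyticity theorem. A {\it flat sequence} on $[0,\ell]$ is a sequence of absolutely continuous functions $y_n:[0,\ell]\to\mathbb C^2$ such that
$$
y_n'=JHy_{n+1},\qquad y_n(0)=0,\qquad n\ge0 .
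$$
Here $y_n$ plays the role of the $n$th derivative of $y_0$.

\head{Theorem 1.3.} {\it Let $H$ be any Hamiltonian, and let $\{\sigma_n\}_{n\ge1}$ be a positive, nondecreasing, unbounded sequence with $\sigma_{2n}=O(\sigma_n)$. The following are equivalent.

1. There is a flat sequence on $[0,\ell]$ such that $y_0\not\equiv0$ and $\max|y_n|\le(C\sigma_n)^n$ for some $C$ and all $n\ge1$.

2. There is a chain in $[0,\ell]$ such that $\inf_n\sigma_n(\delta_1\cdots\delta_n)^{1/n}>0$.}
\medskip

If $H$ is half the identity matrix, then $\delta(I)=|I|/2$. By Carleman's inequality, condition 2 then becomes the Denjoy--Carleman condition $\sum1/\sigma_n<\infty$. For a Krein string with a continuous mass distribution $\mathfrak m$ we have $H\,dt={\rm diag}(dx,d\mathfrak m)$, so $\delta^2$ is the length of a piece of the string times its mass.
\smallskip

Next we describe the model spaces in which (\ref{log}) is the only obstruction. In this theorem admissibility is pointwise, and $\Theta$ need not be meromorphic.

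\head{Theorem 1.4.} {\it For a nonconstant inner function $\Theta$ with Hamiltonian $H$ the following are equivalent.

1. Every $w$ with Lipschitz $\Omega$ satisfying {\rm(\ref{log})} is admissible for $K_\Theta$.

2. Every even $w$, nonincreasing on $[0,\infty)$ and satisfying {\rm(\ref{log})}, is admissible for $K_\Theta$.

3. $\det H>0$ on a set of positive measure.}
\medskip

By the Krein--de Branges formula, condition 3 says that the measure $\mu$ in (\ref{herg}) has positive exponential type. Poltoratski \cite{po} computed the type in terms of the measure itself.
\smallskip

The integral (\ref{log}) and the integral found in \cite{bbh} belong to one continuous family. Let $S_1,\dots,S_N$, $N\ge2$, be increasing affine maps of $[0,1]$ onto non-overlapping subintervals of $[0,1]$ of lengths $a_i$. Let $\mathfrak m=\sum p_i\,\mathfrak m\circ S_i^{-1}$ be the self-similar probability measure with weights $p_i>0$. Put $t=x+\mathfrak m([0,x])$, let $H\,dt={\rm diag}(dx,d\mathfrak m)$ for $t\le2$, and let $H={\rm diag}(1,0)$ for $t>2$. This is the Hamiltonian of a meromorphic inner function $\Theta$.

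\head{Theorem 1.5.} {\it Define $\rho\in(0,1]$ by $\sum(a_ip_i)^{\rho/2}=1$, and let $w$ be $p$-regular. Then $A(w,\Theta)=\infty$ if
\begin{equation}\label{rho}
\int_1^\infty\frac{\Omega(x)}{x^{1+\rho}}\,dx<\infty,
\end{equation}
and $A(w,\Theta)=0$ otherwise.}

\head{Remarks.} 1. The order of the intervals in a chain is essential. Let $H$ be alternately ${\rm diag}(1,0)$ and ${\rm diag}(0,1)$ on adjacent intervals of lengths $k^{-\beta}$, $\beta>1$, which fill $(0,\ell)$, and let $H$ be constant of rank one for $t>\ell$. Every interval of a chain has a jump of $H$ in its interior. If the jumps accumulate at $0$, Theorem 1.2 gives $\alpha(\Theta)=1/\beta$. If they accumulate at $\ell$, there are no chains and $\alpha(\Theta)=0$. The two transfer matrices over $[0,\ell]$ have the same growth.
\smallskip

2. The determinant of $\int_IH$ is known to control the growth of the transfer matrix and the density of the spectrum; see Langer, Reiffenstein and Woracek \cite{lrw} and the earlier work of Romanov \cite{ro}. The number $\rho/2$ in Theorem 1.5 is the spectral exponent of the string \cite{sv}. Smooth bump functions for self-similar Laplacians were constructed in \cite{rst}.
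\smallskip

3. Theorem 1.1 determines the critical power only up to the factor $C_p$. It does not cover the case $p=1$ or oscillating majorants. To read it in terms of the zeros of $\Theta$ one needs information on $H$; an example is given at the end of \S 6.
\medskip

In \S 2 we collect the necessary facts on canonical systems and pass from $K_\Theta$ to $L^2(\mu)$. In \S 3 we prove three estimates which are uniform in $H$. Theorem 1.1 is proved in \S 4, Theorems 1.2 and 1.3 in \S 5, and Theorems 1.4 and 1.5 in \S 6.

\sect{\S 2. Model spaces and canonical systems}

The function $\delta(I)$ is continuous in the endpoints of $I$, does not decrease when $I$ is enlarged, and is at most $|I|/2$. Replacing $H$ by $JHJ^{-1}$ replaces $m$ by $-1/m$, $\Theta$ by $-\Theta$, and a flat sequence $y_n$ by $Jy_n$. It changes neither $\delta$ nor $K_\Theta$. At least one of the functions $m$ and $-1/m$ has no linear term in (\ref{herg}). So {\it from now on we assume that $b=0$.}
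\smallskip

We use the following standard facts; see \cite{re} for (a) and (b), and \cite{cl} for (c).
\smallskip

(a) Let $T(t,s;z)$ be the transfer matrix, so that $y(t)=T(t,s;z)y(s)$ for the solutions of (\ref{cs}). Then $\det T=1$, and the entries of $T$ are real entire functions of the Cartwright class.
\smallskip

(b) There is an isometry $V:L^2(\mu)\to L^2(H)$ which takes $(x-z)^{-1}$ to $\psi_z$ for all nonreal $z$. The operator ${\cal R}(z)=V(x-z)^{-1}V^*$ is the resolvent of the system. That is, for $h\in L^2(H)$ the element ${\cal R}(z)h$ has a locally absolutely continuous representative $y$ with
\begin{equation}\label{res}
y'=JH(zy+h),\qquad y(0)=\big((h,\psi_{\bar z}),\,0\big)^T .
\end{equation}
In particular, $\|\psi_z\|^2=\im m(z)/\im z$.
\smallskip

(c) If $\Theta=(m-i)/(m+i)$ is inner, then the formula
$$
Ug(z)=\frac1{\sqrt\pi\,(m(z)+i)}\int_\R\frac{g(x)\,d\mu(x)}{x-z}
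$$
defines a unitary operator from $L^2(\mu)$ onto $K_\Theta$.
\medskip

For a $p$-regular $w$ we write $G(s)=\Omega(e^s)=F(s)^p$, $s\ge0$. Both $F$ and $G$ are convex and nondecreasing, and $F'$, $G'$ denote their right derivatives. Since $F$ is unbounded and $p>1$, we have
\begin{equation}\label{small}
\log r=o(\Omega(r)),\qquad r\to\infty .
\end{equation}

\head{Lemma 2.1.} {\it Let $w$ be $p$-regular. Then for $r\ge1$
\begin{equation}\label{leg}
M_n(w)\le r^{n+1}w(r),\qquad\mbox{where }n=[G'(\log r)].
\end{equation}
Let $\nu$ be a positive measure on $\R$. If $h/w\in L^2(\nu)$, then $\|x^nh\|_{L^2(\nu)}\le CM_n(w)$ for all $n\ge0$. Conversely, these inequalities imply that $h/w^a\in L^2(\nu)$ for $0<a<1$.}

\head{Proof.} The function $x^{n+1}w(x)$ does not decrease on $[1,r]$, and $x^nw(x)$ does not increase on $[r,\infty)$. This gives (\ref{leg}). The second statement follows from $|x|^nw(x)\le M_n(w)/w(1)$. In the converse direction, (\ref{leg}) gives
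$$
\int_{|x|\ge r}|h|^2d\nu\le Cr^2w(r)^2 .
$$
It remains to sum over the sets $\{k\le\Omega<k+1\}$ and use (\ref{small}). $\bigcirc$

\head{Lemma 2.2.} {\it Let $\Theta$ be inner and $f=Ug$. Then $x^nf\in L^2(\R)$ for all $n$ if and only if
\begin{equation}\label{mom}
x^ng\in L^2(\mu),\qquad\int x^ng\,d\mu=0,\qquad n\ge0 .
\end{equation}
In this case $z^nf=U(x^ng)$.}

\head{Proof.} If $g,xg\in L^2(\mu)$, then $g\in L^1(\mu)$ and
\begin{equation}\label{comm}
U(xg)-zUg=\frac1{\sqrt\pi\,(m+i)}\int g\,d\mu .
\end{equation}
Hence (\ref{mom}) implies that $z^nf=U(x^ng)$.

Conversely, let $xf\in L^2$. By Smirnov's theorem, both $zf$ and $z\Theta\bar f$ are in $H^2$, so $zf\in K_\Theta$. Write $(z-i)f=Uh$ and put $g_1=h/(x-i)$. Since $Uh(i)=0$, we have $\int g_1d\mu=0$. Now (\ref{comm}) gives $Uh=(z-i)Ug_1$, and so $g=g_1$. Thus $xg\in L^2(\mu)$, $\int g\,d\mu=0$ and $zf=U(xg)$. We continue by induction. $\bigcirc$
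\medskip

By duality, the polynomials are not dense in $L^2(w^{2a}\mu)$ if and only if (\ref{mom}) holds for some $g\ne0$ with $g/w^a\in L^2(\mu)$. Therefore the two lemmas show that for inner $\Theta$
\begin{equation}\label{equal}
A(w,\Theta)=A(w,\mu).
\end{equation}

\sect{\S 3. Three estimates}

For an interval $I$ and $r>0$ put
$$
L(I,r)=\sup\sum_k\log^+\big(r\,\delta(I_k)\big),
$$
where the supremum is over finite families of non-overlapping intervals $I_k\subset I$. This quantity is monotone in $I$ and in $r$, and $L(I,r)\le r|I|$. The first two lemmas say that it measures the growth of solutions across $I$. They are closely related to the estimates in \cite{lrw}, and the rescaling in Lemma 3.2 follows the idea of \cite{ro}. We give direct proofs.

\head{Lemma 3.1.} {\it Let $z$ be nonreal and $Q(t)=\int_t^\infty\langle H\psi_z,\psi_z\rangle$. For $0\le s<t$ and $r\ge|z|$ we have
\begin{equation}\label{dec}
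Q(t)\le Q(s)\exp\Big(-\frac{|\im z|}{r}\,L([s,t],r)\Big),
\end{equation}
\begin{equation}\label{type}
Q(t)\le Q(s)\exp\Big(-2|\im z|\int_s^t\sqrt{\det H}\Big).
\end{equation}}

\head{Proof.} We may assume that $\im z>0$ and $Q(t)>0$. Write $\psi_z=\psi=(\psi_1,\psi_2)^T$. By (\ref{cs}), $(\im\psi_1\bar\psi_2)'=-\im z\,\langle H\psi,\psi\rangle$. Together with (b) this gives $\im\psi_1\bar\psi_2=Q\im z$. So $\zeta=\psi_1/\psi_2$ is a path in $\Cp$ on $[s,t]$.

For $\zeta\in\Cp$ and a real matrix $X\ge0$ put
$$
q_\zeta(X)=\frac{\langle Xv,v\rangle}{\im\zeta},\qquad v=(\zeta,1)^T .
$$
Completing the square, we see that $q_\zeta(X)\ge2\sqrt{\det X}$. Along our path,
$$
q_{\zeta(u)}(H(u))=-\frac{Q'(u)}{Q(u)\im z},
$$
and (\ref{type}) follows.

If $X$ has rank one, then $1/q_\zeta(X)$ is a positive harmonic function of $\zeta$. Harnack's inequality and linearity in $X$ give $q_{\zeta_0}(X)\le e^{d}q_{\zeta_1}(X)$ for all $X\ge0$. Here $d$ is the distance between $\zeta_0$ and $\zeta_1$ in the metric $|d\zeta|/\im\zeta$. Since $\zeta'=-z\,\psi^TH\psi/\psi_2^2$, the speed of our path in this metric is at most $|z|q_\zeta(H)$. Hence the distance from $\zeta(s)$ to $\zeta(u)$ does not exceed
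$$
d(u):=|z|\int_s^uq_\zeta(H)=\frac{|z|}{\im z}\log\frac{Q(s)}{Q(u)} .
$$
It follows that
$$
2|z|\,\delta([s,t])\le|z|\,q_{\zeta(s)}\Big(\int_s^tH\Big)\le\int_s^te^{d(u)}d'(u)\,du=e^{d(t)}-1 .
$$
The function $x^{-1}\log(1+2x\delta)$ does not increase, and so
$$
\log\frac{Q(s)}{Q(t)}\ge\frac{\im z}{|z|}\log\big(1+2|z|\delta([s,t])\big)\ge\frac{\im z}{r}\log^+\big(r\delta([s,t])\big).
$$
To get (\ref{dec}), apply this to non-overlapping subintervals and add the results. $\bigcirc$

\head{Lemma 3.2.} {\it If $I=[s,t]$ and $|z|\le2r$, then
$$
\log\|T(t,s;z)\|\le13L(I,r)+2\log(1+r|I|)+11 .
$$}

\head{Proof.} Divide $I$ into consecutive intervals $I_1,\dots,I_{N+1}$, $N\ge0$, with $\delta(I_k)=e/r$ for $k\le N$ and $\delta(I_{N+1})<e/r$. The last one may be a point. Clearly, $N\le L(I,r)$. Let $X_k=\int_{I_k}H$ for $k\le N$. Let $X_{N+1}=\int_{I_{N+1}}H+\varepsilon\,{\rm Id}$, where $\varepsilon\in(0,e/r]$ is chosen so that $\det X_{N+1}=(e/r)^2$. The matrices $E_k=(rX_k/e)^{1/2}$ are symmetric and have determinant $1$. Hence
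$$
E_kJ=JE_k^{-1},\qquad\|E_k^{-1}\|^2=\|E_k\|^2\le1+r|I| .
$$

If $y$ solves (\ref{cs}), then $E_ky$ solves the same system with $E_k^{-1}HE_k^{-1}$ in place of $H$. The integral of the trace of this matrix over $I_k$ is at most $2e/r$. By Gronwall's inequality, the transfer matrix $T_k$ over $I_k$ satisfies $\|E_kT_kE_k^{-1}\|\le e^{4e}$. For $k<N$,
$$
\|E_{k+1}E_k^{-1}\|^2\le\tr(X_{k+1}X_k^{-1})\le\frac{\det(X_k+X_{k+1})}{\det X_k}\le\big(r\,\delta(I_k\cup I_{k+1})\big)^2 .
$$
Treating even and odd $k$ separately, we get $\sum_{k<N}\log\|E_{k+1}E_k^{-1}\|\le2L(I,r)$.

Now write each factor of $T=T_{N+1}\cdots T_1$ as $E_k^{-1}(E_kT_kE_k^{-1})E_k$. At most four matrices $E_k^{\pm1}$ are not covered by the last estimate. Therefore
$$
\log\|T\|\le4e(N+1)+2L(I,r)+2\log(1+r|I|).\qquad\bigcirc
$$

Let $P_t$ be the operator of multiplication by the indicator of $[0,t]$ in $L^2(H)$. For a bounded function $\Phi$ on $\R$ put $\Phi_H=V\Phi V^*$. The third lemma provides a cutoff in the spectral variable which moves very little across a given interval.

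\head{Lemma 3.3.} {\it Let $0\le s<t$ and $R>0$. There is a continuous function $\Phi:\R\to[0,1]$, equal to $1$ on $[-R/2,R/2]$ and to $0$ outside $(-R,R)$, such that
$$
\|P_s\Phi_H(1-P_t)\|\le C\exp\big(-L([s,t],2R)/1200\big),
$$
where $C$ is an absolute constant.}

\head{Proof.} Put $L=L([s,t],2R)$. By (\ref{res}), the function ${\cal R}(z)P_sh$ coincides on $[s,\infty)$ with a multiple of $\psi_z$. Since $\|{\cal R}(z)\|\le|\im z|^{-1}$, estimate (\ref{dec}) gives
\begin{equation}\label{off}
\|(1-P_t){\cal R}(z)P_s\|\le\frac1{|\im z|}\exp\Big(-\frac{|\im z|}{4R}L\Big),\qquad|z|\le2R .
\end{equation}

Let $N=1+[L/800]$. Define $\Phi$ as the convolution of the indicator of $[-3R/4,3R/4]$ with $N+2$ copies of the uniform probability density on the centered interval of length $R/(2N+4)$. Then $\Phi\in C^{N+1}$ and $|\Phi^{(k)}|\le(12N/R)^k$ for $k\le N+1$. As in the Dyn'kin--Helffer--Sj\"ostrand functional calculus, put
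$$
\widetilde\Phi(x+iy)=\sum_{k=0}^N\Phi^{(k)}(x)\frac{(iy)^k}{k!},\qquad\mbox{so that}\qquad
\bar\partial\widetilde\Phi=\Phi^{(N+1)}(x)\frac{(iy)^N}{2\,N!}.
$$
The Cauchy--Green formula in the rectangle $\Pi=\{|x|<R,\ |y|<R/100\}$ yields
$$
\Phi_H=-\frac1{2\pi i}\int_{\partial\Pi}\widetilde\Phi(z){\cal R}(z)\,dz+\frac1\pi\iint_\Pi\bar\partial\widetilde\Phi(z){\cal R}(z)\,dx\,dy .
$$
The function $\widetilde\Phi$ vanishes on the vertical sides of $\Pi$, and $|\widetilde\Phi|\le e^N$ on the horizontal sides. Inside $\Pi$ we have $|\bar\partial\widetilde\Phi|/|y|\le600NR^{-2}3^{-N}$. By (\ref{off}),
$$
\|(1-P_t)\Phi_HP_s\|\le Ce^{N-L/400}+C2^{-N}\le Ce^{-L/1200}.
$$
It remains to pass to the adjoint operator. $\bigcirc$

\sect{\S 4. Proof of Theorem 1.1}

We prove a more precise, local statement. Fix $\ell>0$ and consider four properties of a majorant $w=e^{-\Omega}$.
\smallskip

(C) There is a chain in $[0,\ell]$ with $\inf_n\delta_1\cdots\delta_nM_n(w)>0$.
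\smallskip

(B) There are numbers $\ell\ge\tau_1>\tau_2>\dots>0$ and $1\le r_1<r_2<\dots$, $r_j\to\infty$, such that
\begin{equation}\label{B}
L([\tau_{j+1},\tau_j],r_j)\ge\Omega(r_{j+1})>0,\qquad j\ge1 .
\end{equation}

(M) There is a function $g$ satisfying (\ref{mom}) such that $g/w\in L^2(\mu)$ and $P_\ell Vg\ne0$.
\smallskip

(F) There is a flat sequence on $[0,\ell]$ with $y_0\not\equiv0$ and $\max|y_n|\le CM_{n+1}(w)$ for $n\ge0$.
\smallskip

\noindent
Each of these properties passes from $w$ to $w^a$, $0<a<1$. It suffices to check (\ref{B}) for large $j$.

\head{Theorem 4.1.} {\it For each $p>1$ there is $c=c(p)>0$ such that, if a $p$-regular majorant $w$ has one of the properties {\rm(C), (B), (M), (F)}, then $w^c$ has all of them.}

\head{Proof.} We prove the implications (C)$\Rightarrow$(B)$\Rightarrow$(M)$\Rightarrow$(F)$\Rightarrow$(B)$\Rightarrow$(C). At each step $w$ may be replaced by a power of it which depends only on $p$.

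\head{Step 1: (C)$\Rightarrow$(B).} Choose $K=K(p)$ so large that $1+pK^{1/p}\le K/4$. For large $j$ define $r_j$ by $\Omega(r_j)=K^j$, and put
$$
s_j=\log r_j,\qquad n_j=[G'(s_j)],\qquad\Sigma_j(n)=\sum_{k\le n}\log^+(r_j\delta_k).
$$
By (C) and (\ref{leg}), $\Sigma_j(n_j)\ge K^j-s_j-C$. By (\ref{small}), $s_j=o(K^j)$, and each term of $\Sigma_j$ is at most $\log^+(r_j\ell)=o(K^j)$. So for large $j$ there is $k_j\le n_j$ with
$$
K^j/2\le\Sigma_j(k_j)\le K^j .
$$
Since $F$ is convex,
$$
n_j(s_{j+1}-s_j)\le pF(s_j)^{p-1}F'(s_j)(s_{j+1}-s_j)\le pF(s_j)^{p-1}F(s_{j+1})=pK^{j+1/p}.
$$
Hence $\Sigma_{j+1}(k_j)\le K^j+pK^{j+1/p}\le K^{j+1}/4$. It follows that $k_j>k_{j-1}$ and
$$
\sum_{k_{j-1}<k\le k_j}\log^+(r_j\delta_k)\ge\frac{K^j}4=\frac{\Omega(r_{j+1})}{4K}.
$$
Taking $\tau_j=\min I_{k_{j-1}}$, we get (B) for $w^{1/(4K)}$.

\head{Step 2: (B)$\Rightarrow$(M).} We cut off alternately in $t$ and in the spectral variable. The scheme resembles the Lebeau--Robbiano iteration in control theory \cite{lr}.

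Let $R_j$ be the power of $2$ with $R_j\le r_j<2R_j$. Among the indices with the same $R_j$ we retain only the last one. If $j<j'$ are consecutive retained indices, then $R_{j'}=R_{j+1}\le r_{j+1}$. So, after renumbering,
\begin{equation}\label{B2}
R_{j+1}\ge2R_j,\qquad L([\tau_{j+1},\tau_j],2R_j)\ge\Omega(R_{j+1}),
\end{equation}
and $\delta([\tau_{j+1},\tau_j])>0$. Write $\chi_j=P_{\tau_j}$. Let $\Phi_j$ be the function given by Lemma 3.3 for $[\tau_{j+1},\tau_j]$ and $R_j$, and let $W_j=V\Phi_jV^*$. With $c=1/2400$ we have
$$
\|W_j\|\le1,\qquad W_{j+1}W_j=W_j,\qquad\|\chi_{j+1}W_j(1-\chi_j)\|\le\varepsilon_j:=Cw(R_{j+1})^{2c}.
$$
By (\ref{small}) and (\ref{B2}),
\begin{equation}\label{tail}
\sum_{k\ge j}\varepsilon_k=O(R_{j+1}^{-N})\qquad\mbox{for every }N .
\end{equation}

The function $(\chi_1-\chi_2)\psi_i$ is nonzero in $L^2(H)$. Otherwise $\psi_i$ would be, on $[\tau_2,\tau_1]$, a nonzero constant vector in the kernel of $\int_{\tau_2}^{\tau_1}H$. Let $h$ be this function divided by its norm. Since $(h,\psi_i)\ne0$ and $\psi_i$ is in the range of $V$, we have $V^*h\ne0$. Moreover, $(W_jh,h)\to\|V^*h\|^2$. Fix $j_0\ge2$ such that
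\begin{equation}\label{start}
(W_{j_0}h,h)>\sum_{j\ge j_0}\varepsilon_j ,
\end{equation}
and define
$$
u_{j_0}=W_{j_0}h,\qquad u_{j+1}=W_{j+1}(1-\chi_{j+1})u_j,\quad j\ge j_0 .
$$
Then $\|u_j\|\le1$ and $\|\chi_{j+1}u_j\|\le\varepsilon_j$; for $j=j_0$ we use that $\chi_{j_0}h=0$. Since $W_{j+1}u_j=u_j$,
$$
\|u_{j+1}-u_j\|=\|W_{j+1}\chi_{j+1}u_j\|\le\varepsilon_j .
$$
We can write $u_j=Vg_j$, where $g_j$ vanishes outside $[-R_j,R_j]$. Therefore
$$
\sum_j\|(g_{j+1}-g_j)/w^c\|_{L^2(\mu)}\le C\sum_jw(R_{j+1})^c<\infty .
$$
Thus the $g_j$ converge to a function $g$ with $g/w^c\in L^2(\mu)$. Put $u=Vg$. By (\ref{start}), $(u,h)\ne0$, and so $P_\ell u\ne0$.

It remains to show that the moments of $g$ vanish. By (\ref{tail}), for every $N$,
$$
\|\chi_ju\|\le\|\chi_ju_{j-1}\|+\|u-u_{j-1}\|=O(R_j^{-N}).
$$
The norms $\|\psi_{iR_j}\|$ are bounded. By (\ref{dec}) and (\ref{B2}),
$$
\|(1-\chi_j)\psi_{iR_j}\|\le w(R_{j+1})^{1/4}\|\psi_{iR_j}\|=O(R_j^{-N}).
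$$
Consequently,
$$
\int\frac{g(x)\,d\mu(x)}{x+iR_j}=(u,\psi_{iR_j})=O(R_j^{-N})\qquad\mbox{for every }N .
$$
All the functions $x^ng$ are in $L^1(\mu)$. If $g\mu$ had a first nonzero moment, of order $n$, the modulus of the last integral would be $\asymp R_j^{-n-1}$. So (\ref{mom}) holds, and $w^c$ has property (M).

\head{Step 3: (M)$\Rightarrow$(F).} We have $V(x^ng)={\cal R}(i)h_n$, where $h_n=V((x-i)x^ng)$. Also, $(h_n,\psi_{-i})=\int x^ng\,d\mu=0$. By (\ref{res}), the elements $V(x^ng)$ have representatives $y_n$ with $y_n'=JHy_{n+1}$ and $y_n(0)=0$. On $[0,\ell]$ we have $y_0\not\equiv0$ and, by Lemma 2.1,
$$
|y_n|\le\sqrt\ell\,\|y_{n+1}\|\le CM_{n+1}(w).
$$

\head{Step 4: (F)$\Rightarrow$(B).} We adapt Bang's proof \cite{ba} of the Denjoy--Carleman theorem. Put $N_k=M_k(w^{1/2})$ and
$$
\beta(t)=\sup_{k\ge0}\frac{|y_k(t)|}{N_k},\qquad0\le t\le\ell .
$$
Let $r$ be large and $n=[G'(\log r)/2]$. For $k<n$ the function $x^{k+1}w(x)^{1/2}$ does not increase on $[r,\infty)$, and so
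\begin{equation}\label{low}
N_{k+1}\le rN_k,\qquad k<n .
\end{equation}
Let $\theta=2^{-p/(p-1)}$, and define $r'<r$ by $\Omega(r')=\theta\,\Omega(r)$. Since $G'=pF^{p-1}F'$, we have $G'(\log r')\le G'(\log r)/2<n+1$. Thus for $k\ge n$ the function $x^{k+1}w(x)$ increases on $[1,r']$, and
$$
M_{k+1}(w)\le N_k\sup_{x\ge r'}x\,w(x)^{1/2}.
$$
By (\ref{small}), for large $r$ this gives
\begin{equation}\label{high}
|y_k(t)|\le w(r)^{\theta/3}N_k,\qquad k\ge n,\quad0\le t\le\ell .
\end{equation}
In particular, $y_k/N_k\to0$ uniformly, so $\beta$ is continuous. Also $\beta(0)=0$ and $\beta\not\equiv0$.

Let $0\le s<t\le\ell$. Write $T(t,v;z)=\sum_{j\ge0}T_j(v)z^j$ and put
$$
\Lambda=\max\{\|T(t,v;z)\|:\ s\le v\le t,\ |z|\le2r\}\ge1 .
$$
Then $\|T_j(v)\|\le\Lambda(2r)^{-j}$ and $T_0={\rm Id}$. For $j\ge1$ we have $T_j(t)=0$ and $T_j'=-T_{j-1}JH$. Differentiating $\sum_{j<n-k}T_j(v)y_{k+j}(v)$, we obtain the Taylor formula
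$$
y_k(t)=\sum_{j=0}^{n-k-1}T_j(s)y_{k+j}(s)+\int_s^tT_{n-k-1}(v)JH(v)y_n(v)\,dv,\qquad k<n .
$$
By (\ref{low}) and (\ref{high}), the modulus of the sum is at most $2\Lambda\beta(s)N_k$, and that of the integral is at most $\ell r\Lambda w(r)^{\theta/3}N_k$. For $k\ge n$ we use (\ref{high}) directly. Hence, for all sufficiently large $r$ and all $s<t$,
\begin{equation}\label{bang}
\beta(t)\le\Lambda\big(2\beta(s)+w(r)^{\theta/4}\big).
\end{equation}

For large $j$ let $\tau_j$ be the first point where $\beta=\exp(-2^j)$. These points decrease. Define $r_j$ by $\theta\,\Omega(r_j)/4=2^{j+1}$. For $s=\tau_{j+1}$, $t=\tau_j$ and $r=r_j$, inequality (\ref{bang}) gives $\log\Lambda\ge2^j-\log3$. Since $\log r_j=o(2^j)$, Lemma 3.2 shows that for large $j$
$$
L([\tau_{j+1},\tau_j],r_j)\ge\frac{2^j}{14}=\frac{\theta}{224}\,\Omega(r_{j+1}).
$$
So $w^{\theta/224}$ has property (B).

\head{Step 5: (B)$\Rightarrow$(C).} In each $[\tau_{j+1},\tau_j]$ choose a finite family ${\cal F}_j$ of non-overlapping intervals such that
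\begin{equation}\label{fam}
r_j\delta(I)>1\quad(I\in{\cal F}_j),\qquad\sum_{I\in{\cal F}_j}\log(r_j\delta(I))\ge\frac{\Omega(r_{j+1})}2 .
\end{equation}
Numbering all these intervals from right to left, we get a chain. If $I_n\in{\cal F}_{j+1}$, $j\ge1$, then $r_{j+1}\delta_k>1$ for all $k\le n$. Therefore
$$
\delta_1\cdots\delta_nM_n(w^{1/2})\ge w(r_{j+1})^{1/2}\prod_{k\le n}r_{j+1}\delta_k\ge w(r_{j+1})^{1/2}\prod_{I\in{\cal F}_j}r_j\delta(I)\ge1 .
$$
Thus $w^{1/2}$ has property (C). $\bigcirc$

\head{Proof of Theorem 1.1.} The number $A(w,\mu)$ is the supremum of those $a$ for which $w^a$ has property (M) for some $\ell$. The number $D(w,H)$ is related to (C) in the same way. Theorem 4.1, applied to the majorants $w^a$, gives
$$
c\,D(w,H)\le A(w,\mu)\le c^{-1}D(w,H).
$$
This proves Statement 2 and, by (\ref{equal}), Statement 1.

Now let $\Theta$ be meromorphic. The elements of $K_\Theta$ are continuous on $\R$, and evaluation at $x\in\R$ has norm $(|\Theta'(x)|/2\pi)^{1/2}$. If $f\in K_\Theta$ and $f/w^a\in L^2$, then $z^nf\in K_\Theta$ by Lemma 2.2. Lemma 2.1 gives, for $|x|\ge1$,
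$$
|f(x)|\le C|\Theta'(x)|^{1/2}\inf_n|x|^{-n}M_n(w^a)\le C|\Theta'(x)|^{1/2}|x|\,w(x)^a .
$$
Under the assumption of Statement 3 it follows that $w^{a'}$ is admissible for every $a'<a$. Conversely, $|f|\le w^a$ implies that $f/w^{a'}\in L^2$ for $a'<a$. $\bigcirc$

\sect{\S 5. Limit exponents and Carleman classes}

\noindent{\bf Proof of Theorem 1.2.} The majorant $w_\alpha(x)=\exp(-|x|^\alpha)$ is $2$-regular, and $\alpha(\Theta)=\sup\{\alpha:A(w_\alpha,\Theta)>0\}$.

Suppose that some chain satisfies $\delta_n\ge n^{-1/\alpha}$ for large $n$. Take $a=e^{-\alpha}$. Choosing $x=en^{1/\alpha}$ in the definition of $M_n$, we get $M_n(w_\alpha^a)\ge n^{n/\alpha}$. So $D(w_\alpha,H)>0$, and $\alpha(\Theta)\ge\alpha$ by Theorem 1.1.

Conversely, let $A(w_\alpha,\Theta)>0$. By (\ref{equal}) and Theorem 4.1, some power of $w_\alpha$ has property (B). Consider the chain from Step 5. If $I_n\in{\cal F}_{j+1}$ and $j$ is large, then (\ref{fam}) gives
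$$
\delta_n>\frac1{r_{j+1}},\qquad n\ge{\rm card}\,{\cal F}_j\ge\frac{c\,r_{j+1}^\alpha}{\log r_{j+1}} .
$$
Hence $\liminf\log n/\log(1/\delta_n)\ge\alpha$. $\bigcirc$

\head{Proof of Theorem 1.3.} We may assume that $\sigma_1\ge1$ and $\sigma_{2n}\le\lambda\sigma_n$. Put
$$
\Omega(x)=\Big(\sum_{j\ge0}2^{j/2}\log^+\frac{|x|}{\sigma_{2^j}}\Big)^2,\qquad w_{a,\varepsilon}(x)=e^{-a\Omega(\varepsilon x)},
$$
where $a>0$ and $0<\varepsilon\le1$. These majorants are $2$-regular. We claim that
\begin{equation}\label{car}
(c\sigma_n/\varepsilon)^n\le M_n(w_{a,\varepsilon})\le(C\sigma_n/\varepsilon)^n,\qquad n\ge1,
\end{equation}
with constants depending only on $a$ and $\lambda$.

We have $\Omega(\sigma_{2^j})^{1/2}\le\log\lambda\sum_{k<j}2^{k/2}(j-k)\le C2^{j/2}$. So $\Omega(\sigma_n)\le Cn$, and the point $x=\sigma_n/\varepsilon$ gives the lower bound. For the upper bound we estimate $x^ne^{-a\Omega(x)}$. The case $x\le e\sigma_n$ is trivial. Otherwise $e\sigma_{2^j}\le x\le e\sigma_{2^{j+1}}$ for some $j$ with $2^{j+1}>n$. Choose $k\ge1$ so that $2^{k-1}n<2^{j+1}\le2^kn$. Then $x\le e\lambda^k\sigma_n$ and $\Omega(x)\ge2^j>2^{k-2}n$. Since $\lambda^k\exp(-a2^{k-2})$ is bounded in $k$, (\ref{car}) follows.

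If condition 1 holds, then $w_{1,\varepsilon}$ has property (F) for small $\varepsilon$. By Theorem 4.1, $w_{c,\varepsilon}$ has property (C), and (\ref{car}) gives condition 2. If condition 2 holds, then $w_{1,\varepsilon}$ has property (C) for small $\varepsilon$, and so $w_{c,\varepsilon}$ has property (F). This gives condition 1, because $\sigma_n$ grows at most polynomially and hence $\sigma_{n+1}^{n+1}\le(C\sigma_n)^n$. $\bigcirc$

\sect{\S 6. Logarithmic integrals}

\noindent{\bf Proof of Theorem 1.4.} $1\Rightarrow2$. Let $w$ be as in condition 2. Then $\Omega(x)=O(|x|)$ at infinity. The function
$$
\Omega(1)+\int_1^{\max(1,e|x|)}\frac{\Omega(t)}t\,dt
$$
is therefore Lipschitz. It majorizes $\Omega$ and satisfies (\ref{log}).
\smallskip

$2\Rightarrow3$. Suppose that $\det H=0$ a.e., and fix $\ell$. For a partition $\{I_k\}$ of $[0,\ell]$ we have $\sum\delta(I_k)=\int_0^\ell(\det\widetilde H)^{1/2}$, where $\widetilde H$ equals the mean value of $H$ on each $I_k$. As the mesh tends to zero, $\widetilde H\to H$ in $L^1$, so this sum tends to zero. Thus for each $\varepsilon>0$ there is $\eta>0$ such that $\sum\delta(I_k)\le\varepsilon$ for all non-overlapping families in $[0,\ell]$ with $|I_k|\le\eta$. It follows that
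$$
L([0,\ell],r)\le\varepsilon r+\frac\ell\eta\log^+(r\ell),
$$
and so $L([0,\ell],r)=o(r)$. Choose $R_j\ge3^j$ with $L([0,j],R_j)\le8^{-j}R_j$, and put
$$
\Omega(x)=\Big(\sum_{j\ge1}2^{-j}R_j^{1/2}\log^+\frac{e|x|}{R_j}\Big)^2 .
$$
The norm of the $j$th term in $L^2((0,\infty),x^{-2}dx)$ is $2^{-j}\sqrt{2e}$, so (\ref{log}) holds. The majorant $w=e^{-\Omega}$ is $2$-regular. If it were admissible, some power $w^c$ would have property (B) for some $\ell$, by (\ref{equal}) and Theorem 4.1. By monotonicity, (\ref{B}) would give $c\,\Omega(r)\le L([0,\ell],r)$ for all $r\ge r_1$. This is impossible, since $\Omega(R_j)\ge4^{-j}R_j$.
\smallskip

$3\Rightarrow1$. This part is a reduction to the classical theorem. Choose $\ell<\ell'$ with $\sigma=\int_0^\ell\sqrt{\det H}>0$ and $\delta([\ell,\ell'])>0$. Put $T(z)=T(\ell,0;z)$, and let $k\not\equiv0$ be a component of the vector function
$$
\frac{\psi_z(\ell)}{m(z)+i}=T(z)\Big(\frac{1+\Theta(z)}2,\ \frac{1-\Theta(z)}{2i}\Big)^T,\qquad z\in\Cp .
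$$
Almost everywhere on $\R$ we have $\Theta\bar k=k$ and $|k|\le\|T\|$.

In the notation of Lemma 3.1, $|\psi_z(t)-\psi_z(\ell)|\le C|z|Q(\ell)^{1/2}$ for $\ell\le t\le\ell'$. Since $\int_\ell^{\ell'}H$ is positive definite, this implies $|\psi_z(\ell)|\le C(1+|z|)Q(\ell)^{1/2}$. Using (\ref{type}) and $Q(0)=\im m(z)/\im z$, we get
\begin{equation}\label{k}
|k(z)|\le C|z|e^{-\sigma\im z},\qquad\im z\ge1 .
\end{equation}

We use both forms of the multiplier theorem \cite{bm}; see also \cite[\S 1]{bh}. They provide a nonzero entire function $\varphi$ of arbitrarily small exponential type such that $\varphi W$ is bounded on $\R$. Here $W$ is either an entire function of the Cartwright class, or a function such that $\log W$ is nonnegative, Lipschitz and satisfies (\ref{log}). Apply this to the sum of the squares of the entries of $T$ and to $(1+x^2)/w$, and multiply the results. We obtain an entire function $\varphi\not\equiv0$ of type at most $\sigma$ with
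$$
(1+x^2)\,|\varphi(x)|\,\|T(x)\|\le w(x),\qquad x\in\R .
$$

Put $f=\varphi k$. Since $\|T\|\ge1$, we have $|(z+i)^2\varphi(z)|\le e^{\sigma\im z}$ in $\Cp$. By (\ref{k}), $(z+i)f$ is bounded for $\im z\ge1$. It is also bounded for $0<\im z\le1$, because $(z+i)\varphi T$ is of exponential type and bounded on $\R$. Thus $f\in H^2$. The same argument, with $\overline{\varphi(\bar z)}$ in place of $\varphi(z)$, shows that $\Theta\bar f=\bar\varphi k\in H^2$. Hence $f\in K_\Theta$, $f\ne0$ and $|f|\le w$. $\bigcirc$
\medskip

When $L(I,r)$ is comparable to a product of a function of $I$ and a power of $r$, property (B) reduces to the convergence of an integral.

\head{Lemma 6.1.} {\it Let $\rho>0$, and let $\nu$ be a nonzero finite measure on $[0,\ell]$ without atoms. Suppose that
\begin{equation}\label{hom}
c\,\nu(I)r^\rho-C\le L(I,r)\le C\nu(I)r^\rho+C\log r,\qquad I\subset[0,\ell],\quad r\ge2 .
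\end{equation}
Let $w$ be $p$-regular and $a>0$. Then $w^a$ has property {\rm(B)} if and only if {\rm(\ref{rho})} holds.}

\head{Proof.} Assume (\ref{rho}) and take $r_j=2^j$. The numbers $(a\Omega(r_{j+1})+C)/(cr_j^\rho)$ are summable. So for large $j$ we can choose $\tau_j$ such that $\nu([\tau_{j+1},\tau_j])$ equals the $j$th of them. This gives (B).

Conversely, (B), (\ref{hom}) and (\ref{small}) imply $\Omega(r_{j+1})r_j^{-\rho}\le C\nu([\tau_{j+1},\tau_j])$ for large $j$. The integral of $\Omega(x)x^{-1-\rho}$ over $[r_j,r_{j+1}]$ is at most $\rho^{-1}\Omega(r_{j+1})r_j^{-\rho}$. Summing over $j$, we get (\ref{rho}). $\bigcirc$

\head{Proof of Theorem 1.5.} Since $\delta$ vanishes on subintervals of $[2,\infty)$, in property (B) we always have $\tau_2<2$. In view of (\ref{equal}), Theorem 4.1 and Lemma 6.1, it suffices to verify (\ref{hom}) for $\ell=2$. We work in the variable $x\in[0,1]$, so that $\delta(I)^2=|I|\,\mathfrak m(I)$.

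Let $\nu$ be the self-similar probability measure with weights $(a_ip_i)^{\rho/2}$. On each cell $Z=S_{i_1}\cdots S_{i_n}[0,1]$ we have $\nu(Z)=\delta(Z)^\rho$. For $s>1$ let ${\cal Z}_s$ be the finite family of maximal cells with $\delta(Z)\le1/s$. These cells do not overlap, and their union carries both $\mathfrak m$ and $\nu$. They satisfy $\delta(Z)\ge q/s$, where $q=\min\sqrt{a_ip_i}$.

An interval $I$ contains at least $\nu(I)s^\rho-2$ cells of ${\cal Z}_s$. For $s=qr/e$ each of them contributes at least $1$ to $L(I,r)$. This proves the lower bound in (\ref{hom}) for $r>e/q$. For smaller $r$ it is trivial.

An interval $I'$ with $\delta(I')>1/s$ has an endpoint of a cell of ${\cal Z}_s$ in its interior. Hence a non-overlapping family in $I$ has at most $2\nu(I)(s/q)^\rho+4$ such members. Since $\delta\le1$, we conclude that
$$
L(I,r)\le\int_1^r\big(2\nu(I)(s/q)^\rho+4\big)\frac{ds}s\le C\nu(I)r^\rho+4\log r .\qquad\bigcirc
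$$

\head{Remark.} Estimate (\ref{hom}) also holds whenever $\delta(I)^\rho\asymp\nu(I)$. As an illustration, we sketch how this explains the exponent $3/2$ in \cite{bbh}. The equation
$$
-(xu')'+\Big(\frac x4-\frac1x+\frac12\Big)u=zu,\qquad x>0,
$$
has the square summable solution $x^{-1/2}W_{z-1/2,\,i}(x)$, where $W$ is the Whittaker function. Near $0$ this solution is asymptotic to a combination of $x^{-i}$ and $x^{i}$. Up to a unimodular constant, the ratio of the two coefficients is $\Gamma(1-i-z)/\Gamma(1+i-z)$, which is the Blaschke product with zeros $n+i$, $n\in\mathbb N$. Its Hamiltonian is therefore given by $H\,dt=\xi\xi^Tdx$, where $\xi$ is a suitable pair of real solutions for $z=0$. On bounded sets $\delta([x_1,x_2])\asymp(\sqrt{x_2}-\sqrt{x_1})^2$. So (\ref{hom}) holds with $\rho=1/2$, and (\ref{rho}) becomes the integral of \cite[Theorem 1.1]{bbh}.

\end{document}
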